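# The Teichmüller Space of Pinched Negatively Curved Metrics on a Hyperbolic Manifold is Universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed standard arithmetic hyperbolic manifold of dimension $n\ge4$. We prove that there is a $\delta>0$, depending only on $M$, such that for every $0<\epsilon\le\delta$ every finite complex is a homotopy retract of the Teichmüller space $\mathcal T^\epsilon(N)$ of $\epsilon$-pinched negatively curved metrics on some finite cover $N$ of $M$. In particular these spaces are in general not contractible in dimension four, and their fundamental groups can contain any finitely presented group.

## Section 0. Introduction.

Let $N$ be a closed smooth manifold and $0\le\epsilon\le\infty$. A negatively curved metric on $N$ is *$\epsilon$-pinched* if the ratio of any two of its sectional curvatures is at most $1+\epsilon$. Write $\mathcal{MET}^\epsilon(N)$ for the space of these metrics, with the smooth topology. Dividing by rescalings and by the diffeomorphisms homotopic to the identity gives the Teichmüller space $\mathcal T^\epsilon(N)$ of Farrell and Ontaneda [FO1].

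For a hyperbolic surface these spaces are contractible. For a hyperbolic manifold of higher dimension $\mathcal T^0(N)$ is a point, by Mostow rigidity. The question is how much topology appears once the curvature is allowed to vary.

**Remarks.**

**A.** Farrell and Ontaneda showed that, under conditions on $k$ and $n\ge6$, every closed hyperbolic $n$-manifold has a finite cover $N$ with $\pi_k\mathcal T^\epsilon(N)\ne0$ [FO1]. For $n\ge10$ they found disconnected examples [FO2]. Classes of infinite order were found in [BFJ], and other manifolds were treated in [So], [FS]. All these classes come from differential topology: exotic spheres, pseudoisotopies, or diffeomorphisms of discs.

**B.** Mapping class groups of closed oriented negatively curved 4-manifolds are infinitely generated [BG], [Ni], but the diffeomorphisms involved are divided out in $\mathcal T^\epsilon$. I know of no earlier closed hyperbolic 4-manifold for which $\mathcal T^\epsilon$ was shown to be non-contractible.

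Our main result is that, from dimension four on, everything appears. The *standard* arithmetic manifolds are those defined by quadratic forms. Closed ones exist in every dimension, and in even dimensions all arithmetic hyperbolic manifolds are standard.

**Theorem 1.** *Let $M$ be a closed standard arithmetic real hyperbolic manifold of dimension $n\ge4$. There is a $\delta>0$ with the following property. For every finite simplicial complex $Z$ and every $0<\epsilon\le\delta$ there are a finite sheeted cover $N$ of $M$ and continuous maps*
$$Z\longrightarrow\mathcal{MET}^\epsilon(N)\longrightarrow\mathcal T^\epsilon(N)\hookrightarrow\mathcal T^\delta(N)\longrightarrow Z$$
*whose composition is homotopic to the identity. The two middle maps are the natural ones. A given vertex of $Z$ can be sent to the hyperbolic metric, and the homotopy fixes that vertex.*

**Corollary.** *Let $M$ and $\epsilon$ be as above. Given a finitely presented group $\pi$, finitely generated abelian groups $A_2,\dots,A_{k_0}$ and an integer $c$, there is a finite sheeted cover $N$ such that $\mathcal T^\epsilon(N)$ has at least $c$ components, $\pi$ is a retract of $\pi_1\mathcal T^\epsilon(N)$, and $A_k$ is a direct summand of $\pi_k\mathcal T^\epsilon(N)$ for $2\le k\le k_0$. The same holds for $\mathcal{MET}^\epsilon(N)$.*

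The basepoint is the hyperbolic metric. The classes obtained are of a different nature from those in Remark A:

**Addendum.** *Given $\epsilon_1>0$, we can choose $\delta$ so that the map $Z\to\mathcal{MET}^\epsilon(N)$ of Theorem 1 is null-homotopic in $\mathcal{MET}^{\epsilon_1}(N)$.*

Some comments on these statements follow.

**1.** The constant $\delta$ does not depend on $Z$. Thus for one fixed $\epsilon$ the covers of one fixed manifold exhibit all finite homotopy types as retracts. For example, $\pi_1\mathcal T^\epsilon(N)$ can contain a finitely presented group with unsolvable word problem.

**2.** By the Addendum, no invariant of smooth or topological bundles detects these classes, and the kernel of $\pi_*\mathcal T^\epsilon(N)\to\pi_*\mathcal T^\infty(N)$ can be as complicated as we like.

**3.** Our $\delta$ is small and not explicit. In contrast with [FO1], we prove nothing about the non-contractibility of $\mathcal T^\infty$. We also do not treat non-arithmetic manifolds or moduli spaces.

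**4.** The proof builds a mechanical linkage inside $N$. The model for such a result is the universality theory of Mnëv [Mn] and Kapovich–Millson [KM]; for Boolean encodings of complexes see [SW]. Our hinges are a form of the bending of Johnson–Millson [JM]. Our bars are made from the rigid manifolds of Kerckhoff–Storm [KS], by a convex combination argument in the spirit of [BC]. The slow interpolation in a wide collar is that of [GT], [FJ], [FO1].

We deduce Theorem 1 from two more technical results, which need some notation. Fix $0<\theta<1$ and put $\eta=\theta/100$. A *$\theta$-system* is a finite set $V$ of variables, each of type $p$ or type $q$, together with finitely many constraints of two kinds:

- **(S)** $x=y+z$, where $x,y,z$ are distinct variables of type $p$;
- **(D)** $x=\alpha$ or $y=\beta$, where $x$ has type $p$, $y$ has type $q$, and $\alpha,\beta\in\{-\theta,0,\theta\}$ satisfy $\alpha\beta=0$.

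We require that each variable occur in at most three constraints, and that the incidence graph of variables and constraints be connected.

Let $Sol\subset[-\theta,\theta]^V$ be the compact set of solutions. It contains $0$. Write $|\cdot|$ for the distance to $0$ in $\mathbb R/2\pi\mathbb Z$. Let $App\subset(\mathbb R/2\pi\mathbb Z)^V$ be the set of approximate solutions, defined by $|x-y-z|\le\eta$ for each (S) and $\min(|x-\alpha|,|y-\beta|)\le\eta$ for each (D).

**Theorem 2.** *For every $\theta$ and every finite simplicial complex $Z$ with base vertex $z_0$ there are a $\theta$-system and continuous maps $s:Z\to Sol$ and $r:App\to Z$, with $s(z_0)=0$, such that the following holds. If $u\in App$ is within $\eta$ of $s(z)$ in every coordinate, then $r(u)$ lies in the smallest simplex containing $z$.*

**Theorem 3.** *Let $M$ be as in Theorem 1. There are arbitrarily small $\theta>0$ for which there is a $\delta>0$ with the following property. For every $\theta$-system and every $0<\epsilon\le\delta$ there are*

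1. *a finite sheeted cover $N$ of $M$ and a continuous map $\sigma:Sol\to\mathcal{MET}^\epsilon(N)$, with $\sigma(0)$ the hyperbolic metric;*
2. *an open and closed set $O\subset\mathcal T^\delta(N)$ containing all the classes $[\sigma(x)]$;*
3. *a continuous map $u:O\to App$ such that $u[\sigma(x)]$ is within $\eta$ of $x$ in every coordinate.*

*Moreover $\|\sigma(x)-\sigma(0)\|_{C^2}\le c\,\theta$, where $c$ depends only on $M$.*

Section 1 derives Theorem 1, the Corollary and the Addendum from these. Theorem 2 is proved in Section 2 and Theorem 3 in Section 3.

## Section 1. Proof of Theorem 1 and the Corollary.

Take $\theta,\delta$ from Theorem 3, and apply that theorem to the system given by Theorem 2. The first map of Theorem 1 is $\sigma\circ s$. The last map is $r\circ u$ on $O$ and is constant elsewhere. It is continuous because $O$ is open and closed. The composition sends each $z$ into the smallest simplex containing $z$, so it is linearly homotopic to the identity, fixing the vertices. This proves Theorem 1.

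If $\theta$ is small in terms of $\epsilon_1$, the last assertion of Theorem 3 shows that the segment from $\sigma(x)$ to $\sigma(0)$ lies in $\mathcal{MET}^{\epsilon_1}(N)$. This proves the Addendum.

For the Corollary, take the product of a finite 2-complex with fundamental group $\pi$ and the $(k_0+1)$-skeleton of a finite type model of $\prod_kK(A_k,k)$. Add $c$ isolated points and apply Theorem 1.

## Section 2. Proof of Theorem 2.

The case of a point is trivial. Otherwise, after barycentric subdivision, $Z$ has vertices $1,\dots,k$ with $k\ge2$, and any set of pairwise adjacent vertices spans a simplex. Write $z_1,\dots,z_k$ for barycentric coordinates.

We first describe a system which is not quite of the required form. Its variables are:

- $t_i$ for $i\le k$, and $a_i,b_i$ for $i<k$, all of type $p$; we also write $a_k$ for $t_k$;
- $w_i$ for $i<k$, of type $q$;
- $c_{i,l}$ for $i\le k$ and $1\le l\le2k$, of type $q$ for odd $l$ and type $p$ for even $l$.

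Write $x\Rightarrow y$ for "$x=0$ or $y=\theta$". The constraints are
$$t_1=\theta,\qquad t_i=a_i+b_i,\qquad b_i\Rightarrow w_i\Rightarrow t_{i+1}\qquad(i<k),$$
$$a_i\Rightarrow c_{i,1}\Rightarrow\cdots\Rightarrow c_{i,2k}\qquad(i\le k),$$
$$c_{i,2j-1}=0\ \text{ or }\ c_{j,2i}=0\qquad(i<j\text{ non-adjacent}).$$

Put $\tau_l(y)=\theta\min(1,\max(0,2^lky-1))$. Then $\tau_l(y)\ne0$ implies $\tau_{l+1}(y)=\theta$. For $z\in Z$ let $m_i=\max_{j\ge i}z_j$, and set
$$t_i=\tau_{2i}(m_i),\quad b_i=\tau_{2i}(m_{i+1}),\quad a_i=t_i-b_i,\quad w_i=\tau_{2i+1}(m_{i+1}),\quad c_{i,l}=\tau_{2k+l}(z_i).$$
These values lie in $[0,\theta]$ and satisfy all the constraints. Indeed, $m_1\ge1/k$ gives $t_1=\theta$. If $a_i\ne0$ then $z_i=m_i$ and $\tau_{2i}(z_i)\ne0$, so $c_{i,1}=\theta$. Finally $z_iz_j=0$ for non-adjacent $i,j$. Note for later use that
$$a_i\ne0\ \text{ implies }\ z_i>0.\tag{2.1}$$

At $z_0$ all the values lie in $\{0,\theta\}$. Subtract these values from the variables. The sums keep the form (S), and every disjunction takes the form (D).

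The constraint $t_1=\theta$ becomes $\tilde t_1=0$, where $\tilde t_1=t_1-\theta$. Replace it by the two constraints "$\tilde t_1=0$ or $y=0$" and "$\tilde t_1=0$ or $y=\theta$", where $y$ is a new variable of type $q$. We now have a $\theta$-system. The values above, shifted and with $y=0$, define $s$.

Given a point of $App$, undo the shift. The two new constraints give $|t_1-\theta|\le\eta$. If $x\Rightarrow y$ is a constraint and $|x|>\eta$, then $|y|>\theta/2$. If $|t_i|>\theta/2$ and $i<k$, then either $|a_i|>\theta/5$, or $|b_i|>\theta/5$ and hence $|t_{i+1}|>\theta/2$. So $|a_i|>\theta/5$ for some $i$.

Put $f_i=\max(0,|a_i|-\theta/10)$. These numbers are not all zero. If $f_i>0$ then $|c_{i,l}|>\theta/2$ for all $l$, so the indices with $f_i>0$ are pairwise adjacent. Therefore
$$r=(f_1,\dots,f_k)\Big/\sum f_i$$
is a point of $Z$. If the given point is within $\eta$ of $s(z)$, then $f_i>0$ implies $z_i>0$ by (2.1). This proves Theorem 2.

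## Section 3. Proof of Theorem 3.

We interpret the variables as hinge angles (part II) and build a convex hyperbolic handlebody that can be deformed according to any solution (part III). We then attach rigid pieces which forbid all other deformations (part IV), and implant the result in a finite cover (part V). Finally we read the angles off an arbitrary $\delta$-pinched metric (part VI). To obtain a uniform $\delta$, all the local pieces are chosen from a finite list that does not depend on the system.

### I. Preliminaries.

Write $M=\mathbb H^n/\Gamma$. After passing to a finite cover, $\Gamma$ is a finite index group of orientation preserving integral isometries of a form $\langle\,,\rangle$ over the integers of a totally real field. The form has signature $(n,1)$ at one place and is positive definite at the others. It is anisotropic because $M$ is closed.

Subspaces and isometries defined over the field are called *rational*. They are dense among all subspaces and isometries, and the rational rotations about a rational subspace of codimension two are dense in the circle. The stabilizer in $\Gamma$ of a rational subspace acts cocompactly on it, and has a finite index subgroup acting trivially on the orthogonal complement.

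We write $g^0$ for the standard hyperbolic metric on any quotient of $\mathbb H^n$. We use three known results.

**(KS)** [KS, Theorem 1.1]. The holonomy of a compact hyperbolic $n$-manifold $W$ with totally geodesic boundary, $n\ge4$, is locally rigid: its conjugacy class is open in $Hom(\pi_1W,Isom\,\mathbb H^n)$.

**(BHW)** [BHW]. Geometrically finite subgroups of $\Gamma$ are separable. Hence, if $H\subset\Gamma$ is convex cocompact, every compact subset of $\mathbb H^n/H$ embeds in a finite cover of $M$ covered by $\mathbb H^n/H$.

**(LG)** [CDP, Chapter 3]. Given $\lambda$, there are $\mu,\lambda'$ and $R\ge\lambda'$ with the following property. Suppose a unit speed path $c$ in $\mathbb H^n$ satisfies $|s-t|\le\lambda\,d(c(s),c(t))$ whenever $|s-t|\le R$. Then $|s-t|\le\lambda'd(c(s),c(t))+\lambda'$ for all $s,t$, and $c$ is within Hausdorff distance $\mu$ of the geodesic joining its ends.

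**Lemma 3.1.** *Let $A\subset\mathbb H^n$ be closed, connected and $\mu$-quasiconvex. Let $f$ be the convolution of $d(\cdot,A)$ with a fixed smooth radial bump function of mass one supported in the unit ball. Let $A_r$ be the component of $\{f\le r\}$ containing $A$. For $r\ge r_0(\mu)$ the set $A_r$ is convex and lies within $r+1$ of $A$. Its boundary is smooth, has principal curvatures at least $1/2$, and has local geometry bounded in terms of $n$.*

**Proof.** Suppose the $A_i$ are $\mu$-quasiconvex and $d(o,A_i)\to\infty$. Their visual diameters from $o$ tend to zero, so a subsequence converges to a point at infinity. Then $d(\cdot,A_i)-d(o,A_i)$ converges locally uniformly to a Busemann function. Convolution makes the convergence smooth, and changes a Busemann function only by a constant.

So, far from $A$, we have $|\nabla f|\ge1/2$ and the level sets of $f$ are $C^2$-close to horospheres. A closed, connected, locally convex set is convex. All derivatives of $f$ are bounded because $d(\cdot,A)$ is 1-Lipschitz. This proves the Lemma.

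A tensor will be called $O(\theta)$ if, for each $j$, its $C^j$ norm is at most $c_j\theta$, where $c_j$ depends only on choices made before $\theta$.

A compact hyperbolic manifold $(C,g^0)$ with strictly convex boundary lies in a complete one, $X=C\cup(\partial C\times[0,\infty))$. The last coordinate $t$ is the distance to $C$.

**Lemma 3.2.** *Suppose $\partial C$ has bounded local geometry and principal curvatures bounded below by a positive constant. Let $g_x=g^0+O(\theta)$ be a continuous family of hyperbolic metrics on $C$. If $\theta$ is small in terms of these bounds, then $\partial C$ is strictly convex for each $g_x$. After pulling back by diffeomorphisms supported in a thin collar, the $g_x$ extend to a continuous family of complete hyperbolic metrics $g^0+O(\theta)$ on $X$.*

*Outside $C$ these have the form $dt^2+e^{2t}h_x(t)$, with $h_x(t)$ a polynomial in $e^{-2t}$. Where $g_x=g^0$ along the collar, nothing is changed, and the extension equals $g^0$ along the corresponding normal rays.*

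**Proof.** The inward normal exponential maps of $\partial C$ for $g_x$ and $g^0$ differ by a map that is $O(\theta)$-close to the identity. Cut this map off inside the collar and pull back by it. Near $\partial C$ the metric is then
$$dt^2+g_x\big((\cosh t+\sinh t\,B_x)\,\cdot\,,\ (\cosh t+\sinh t\,B_x)\,\cdot\,\big),$$
where $B_x>0$ is the shape operator. This formula defines a hyperbolic metric for all $t\ge0$, with the stated properties. This proves the Lemma.

### II. Hinges.

Choose a rational subspace $S_p$ of codimension two and an image $S_q$ of it under a rational isometry. We require that both meet some copy of $\mathbb H^3$ orthogonally, in two geodesics that are not coplanar. This is an open condition on the isometry. Let $R_p(x)$ and $R_q(x)$ be the rotations through the angle $x$ about $S_p$ and $S_q$. They are rational for the same dense set of angles, and $\theta$ will be taken from this set.

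**Lemma 3.3.** *We have $R_p(x)R_q(y)R_p(x')R_q(y')=1$ if and only if, modulo $2\pi$, $x'=-x$, $y'=-y$, and one of $x,y$ is zero.*

**Proof.** The conditions are clearly sufficient. For the converse work in $SL_2(\mathbb C)$, with
$$R_p(x)=\begin{pmatrix}e^{ix/2}&0\\0&e^{-ix/2}\end{pmatrix},\qquad R_q(y)=\cos\tfrac y2\,I+\sin\tfrac y2\begin{pmatrix}i\kappa&b\\c&-i\kappa\end{pmatrix}.$$
Here $\kappa$ is the hyperbolic cosine of the complex distance between the two geodesics. It is not real, so $bc=\kappa^2-1\ne0$.

The equation reads $R_p(x)R_q(y)R_p(x')=\pm R_q(-y')$. Comparing moduli of off-diagonal entries gives $\cos y=\cos y'$. The first diagonal entry of $R_q(y)$ has squared modulus $\cos^2\frac y2+|\kappa|^2\sin^2\frac y2-\operatorname{Im}\kappa\,\sin y$, so $\sin y=-\sin y'$. Hence $y'=-y$.

If $y=0$ then $x'=-x$. Otherwise both off-diagonal entries and at least one diagonal entry of $R_q(y)$ are non-zero. Then $e^{i(x-x')/2}=e^{i(x+x')/2}=\pm1$, so $x=x'=0$. This proves the Lemma.

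We introduce nine *slots* $e$, each with a rational subspace $S_e$ and its rotation group $R_e$:

| slot | $P_1,P_2,P_3$ | $Q_1,Q_2$ | $Q^\pm$ | $P^\pm$ |
|---|---|---|---|---|
| subspace | $S_p$ | $S_q$ | $R_p(\pm\theta)S_q$ | $R_q(\pm\theta)S_p$ |

In the last two columns $R_e$ is the corresponding conjugate of $R_q$ or $R_p$. A *word* is a cyclic sequence $(e_1,\dots,e_m)$ of distinct slots, $2\le m\le4$. Its *equation* is
$$R_{e_1}(x_1)\cdots R_{e_m}(x_m)=1.\tag{3.1}$$

We rewrite a $\theta$-system using such equations. Variables of type $p$ occupy the slot $P_1$ and those of type $q$ the slot $Q_1$. The primed variables below are new for each constraint.

- A constraint (S) is replaced by the equations of $(P_1,P_2)$, $(P_1,P_3)$ and $(P_1,P_2,P_3)$, in the variables $(y,y')$, $(z,z')$ and $(x,y',z')$.
- A constraint (D) with $\beta=0$ is replaced by the equation of $(P_1,Q_1,P_2,e)$ in the variables $(x,y,x',y')$. Here $e=Q^\pm$ if $\alpha=\pm\theta$, and $e=Q_2$ if $\alpha=0$.
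- A constraint (D) with $\beta=\pm\theta$ is replaced by the equation of $(Q_1,P_1,Q_2,P^\pm)$ in the variables $(y,x,y',x')$.

After conjugation, the equation in the second item is
$$R_p(x-\alpha)R_q(y)R_p(x'+\alpha)R_q(y')=1.$$
By Lemma 3.3 its solutions satisfy (D). The third item is symmetric.

Every point of $Sol$ gives a solution of all the equations, on setting each primed variable equal to minus the unprimed one. Conversely, suppose an assignment of angles is, for each equation separately, within $\eta/7$ of a solution of that equation. Then its unprimed part lies in $App$. Note that each variable occupies a single slot and occurs in at most three equations.

### III. A handlebody that moves like the linkage.

**The block.** First put $\theta=0$. In each $S_e$ choose $n$ rational geodesics whose endpoints span the linear subspace defined by $S_e$, with all $18n$ endpoints distinct. Apply Lemma 3.1 to the union of these geodesics and a ball meeting them all. We obtain a convex set $K$ which, outside a compact set, is a disjoint union of round half-tubes about the ends of the geodesics. Call these the *far tubes*, and let $r_1$ be their radius.

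Fix a parallel unit normal $\nu_e$ to each $S_e$. The directions $\pm\nu_e$ give two curves on the boundary of each far tube of the slot $e$. Extend all the $+$ curves of $e$, inside $\partial K$, to a common vertex, forming a star $L_e^+$. Form $L_e^-$ in the same way. For all $e\ne f$ join the vertex of $L_e^+$ to the vertex of $L_f^-$ by an arc in $\partial K$. Since $\partial K$ is connected and has dimension at least three, we can arrange that these curves meet only at the vertices.

A word determines disjoint trees $T_1,\dots,T_m$, where $T_i$ consists of $L^+_{e_i}$, $L^-_{e_{i+1}}$ and the arc between them. Indices are taken modulo $m$.

Now let $\theta$ be small and positive. Choose a map which is the appropriate rotation on the far tubes of $P^\pm$ and $Q^\pm$, is the identity on the other far tubes, and is $O(\theta)$-close to the identity on the compact remainder. Replace $K$ and the curves by their images. The boundary stays strictly convex, with bounds independent of $\theta$.

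**Moving a block.** Use normal coordinates $(y,w)\in S_e\times\mathbb R^2$ about $S_e$. Fix a compactly supported function $\chi(w)$ which is $1$ near $r_1\nu_e$, and $0$ near $0$ and near $-r_1\nu_e$. Put
$$\Psi_{e,x}(y,w)=R_e(x\chi(w))(y,w).$$
This map commutes with the translations along geodesics in $S_e$. It is the identity near the $-$ curves and is $R_e(x)$ near the $+$ curves.

Given a solution of (3.1) with $|x_i|\le\theta$, put $p_0=1$ and $p_i=p_{i-1}R_{e_i}(x_i)$, so that $p_m=p_0$. Define $\Phi:K\to\mathbb H^n$ to be

- $p_{i-1}\Psi_{e_i,x_i}$ on the far tubes of $e_i$;
- the identity on the far tubes of the slots not in the word;
- $p_i$ on a fixed neighborhood of $T_i$.

These prescriptions agree where they overlap. On the compact remainder, interpolate with the identity using a fixed cutoff function in the ball model. Then $\Phi^*g^0=g^0+O(\theta)$ is hyperbolic. It equals $g^0$ near each $T_i$, and it equals $\Psi_{e_i,x_i}^*g^0$ on the far tubes of $e_i$.

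**The handlebody.** For each of the $9n$ geodesics $\ell$ choose a long translation $a_\ell\in\Gamma$ along $\ell$, acting trivially on the orthogonal complement. Truncate the two far tubes of $\ell$ along cross-sections matched by $a_\ell$, and glue them. From now on $K$ denotes the truncated block.

The result is a compact hyperbolic handlebody $C_0$ with strictly convex boundary. Its group $H_0\subset\Gamma$ is free on the $a_\ell$, and its universal cover is the convex set $\widetilde C_0=\bigcup_{h\in H_0}hK$. The curves close up to a graph $L\subset\partial C_0$. Let $F_e\subset H_0$ be generated by the $a_\ell$ of the slot $e$. This group commutes with $R_e$.

Given a system, let $H_0$ act on its set of equations as follows. For each variable in the slot $e$, choose a cyclic permutation of the equations in which it occurs, and let every generator of $F_e$ act on them by this permutation. These generators fix the equations that do not involve $e$. The action is transitive. It defines a finite cover $C_1=\widetilde C_0/H_1$ of $C_0$, with one block for each equation.

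Let $L_1\subset\partial C_1$ be the graph whose part in each block is the union of the trees $T_i$ of that block's word. For $x\in Sol$ give each block the metric $\Phi^*g^0$. These metrics fit together, since blocks joined by a handle of the slot $e$ have the same variable in that slot. Applying Lemma 3.2, we obtain:

**Lemma 3.4.** *There is a continuous family of hyperbolic metrics $g_x=g^0+O(\theta)$ on $\mathbb H^n/H_1$, $x\in Sol$, with $g_0=g^0$, such that:*

1. *$g_x=g^0$ near $L_1$ and near the normal rays issuing from it. The neighborhoods are lifted from fixed neighborhoods of the edges of $L$.*
2. *Near each component of $\widetilde L_1$ the developing map of $g_x$ is therefore an isometry $p$ of $\mathbb H^n$. If a variable with value $x_v$ occupies the slot $e$ of the block $hK$, and $p^\pm$ belong to the components containing $hL_e^\pm$, then $(p^-)^{-1}p^+=hR_e(x_v)h^{-1}$.*

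We now fix $\theta$. We take it small enough that Lemma 3.2 can be applied once more, with these $O(\theta)$ bounds, to any boundary supplied by Lemma 3.1. This is possible because the bounds in Lemma 3.1 depend only on $n$.

### IV. Making the bars rigid.

**Chains of half-spaces.** Normal rays identify $\partial\widetilde C_0$ with the domain of discontinuity $\Omega$ of $H_0$. So $\widetilde L$ becomes a graph in $\Omega$. Place a small round ball at each vertex, and a chain of at least three smaller balls along each edge, equivariantly. After a small perturbation they are rational.

Their convex hulls form an $H_0$-invariant family $\mathcal D$ of closed half-spaces, finite modulo $H_0$. Two members either have crossing boundaries or have disjoint closures in $\mathbb H^n\cup\partial\mathbb H^n$. The crossing graph is a subdivision of $\widetilde L$. Let $\mathcal D_1\subset\mathcal D$ correspond to $\widetilde L_1$. We take the balls so small that, for every system, each $D\in\mathcal D_1$ lies in the region of Lemma 3.4(1), together with a fixed neighborhood of its ideal boundary.

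Let $C^+$ be a closed metric neighborhood of $\widetilde C_0$ whose interior meets the interior of each $D\in\mathcal D$ and of each non-empty intersection $D\cap E$. Choose points $o_D\in D\cap C^+$ equivariantly. Since the ideal boundary of $D$ lies in $\Omega$, any two metric neighborhoods of $D$ and of $C^+$ have bounded intersection.

**Lemma 3.5.** *There is a $\lambda$, independent of the system, such that in each of the following sets any two points $y,y'$ are joined by a path of length at most $\lambda\,d(y,y')$:*

1. *$C^+\cup\bigcup_{D\in\mathcal D_1}D$;*
2. *$D_0\cup\dots\cup D_s$, where $D_0,\dots,D_s$ is a path without backtracking in the crossing graph of $\mathcal D_1$;*
3. *the same with $s=1$ and either or both half-spaces replaced by their opposites, or with $s=2$ and $D_1$ replaced by its opposite.*

**Proof.** For points in two crossing half-spaces the claim is elementary, and only finitely many angles occur.

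The closure of $D$ shares no ideal point with the closure of $C^+$, nor with the closure of the union of the members disjoint from $D$. So a geodesic from $D$ to one of these sets passes within a bounded distance of $o_D$. This settles the case $y\in D$, $y'\in C^+$; for nearby points use that the two convex sets have overlapping interiors.

For $y\in D$ and $y'\in E$ with $D,E$ disjoint, it gives
$$d(y,y')\ge d(y,o_D)+d(o_D,o_E)+d(o_E,y')-\text{const},$$
and $d(y,y')$ is bounded below by a positive constant. It remains to join $o_D$ to $o_E$ by a path of length at most $\text{const}\cdot(d(o_D,o_E)+1)$. In case 1 use $C^+$. In case 3 there are finitely many configurations.

In case 2, note that each $T_i$ enters each far tube at most once. So a path without backtracking in $\widetilde L_1$ never leaves a block through the tube by which it entered. It therefore follows a geodesic in the tree of blocks, and has bounded length in each block. In particular $\widetilde L_1$ is a forest. Since $H_0$ is convex cocompact, these paths are uniform quasigeodesics. This proves the Lemma.

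**Constants.** Take $R,\lambda',\mu$ from (LG), and put $r=r_0(\mu)$. Choose $r'>r+1$ so large that $g_x=g^0$ at all points which are within $r+1$ of some $D\in\mathcal D_1$ and at distance at least $r'$ from $C^+$. Choose $R_1$ large compared with all these numbers, and $R_2$ large compared with $R_1$. None of these depends on the system.

Choose integral normal vectors $v_D$ to the $\partial D$, equivariantly. Let $\Gamma'\lhd\Gamma$ be the principal congruence subgroup of a large level $m_0$. We may assume:

- **(a)** If $D,E\in\mathcal D$ are at most $R_2$ steps apart in the crossing graph, and $\gamma\partial D$ and $\gamma'\partial E$ are at distance at most $R_2$ for some $\gamma,\gamma'\in\Gamma'$, then $\langle\gamma v_D,\gamma'v_E\rangle=\langle v_D,v_E\rangle$.
- **(b)** No $\Gamma'$-translate of $\partial D$ other than itself passes within $R_2$ of $o_D$, and no non-trivial element of $\Gamma'$ moves $o_D$ by less than $R_2$.

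Indeed, in (a) there are finitely many pairs modulo $H_0$. The two inner products are congruent modulo $m_0$. They are bounded at the given place by hypothesis, and at the other places by definiteness. So they are equal when $m_0$ is large. For (b) apply the same argument to $\gamma v_D-v_D$ and to $\gamma-1$.

Take $D=E$ in (a). Anisotropy then gives $\gamma v_D=\gamma'v_D$. Thus $\partial D$ projects to a closed, embedded, two-sided hypersurface $\Sigma_D$ of $M'=\mathbb H^n/\Gamma'$, and distinct lifts of $\Sigma_D$ are more than $R_2$ apart. By (a) and (b), the $\Sigma_E$ belonging to the different neighbors $E$ of $D$ are disjoint.

**The bodies.** Let $V_D$ be $M'$ cut open along $\Sigma_D$ and along all the $\Sigma_E$, for $E\in\mathcal D$ crossing $D$. For crossing $D,E$ let $V_{DE}=V_{ED}$ be $M'$ cut open along $\Sigma_D\cup\Sigma_E$.

Both $V_D$ and $V_{DE}$ have two faces over $\Sigma_E$, each a copy of $\Sigma_E$ cut along $\Sigma_D$. Glue each of these faces of $V_D$ to the face of $V_{DE}$ on the opposite side of $\Sigma_E$. Doing so for all $E$ gives
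$$W_D=V_D\cup\bigcup_EV_{DE}.$$
This is a finite cover of $M'$ cut along $\Sigma_D$. Hence it is a compact hyperbolic manifold with totally geodesic boundary.

Form the union of the $W_D$, $D\in\mathcal D_1$, in which $W_D$ and $W_E$ share the piece $V_{DE}$. By (b), the part of $D$ within $R_1$ of $C^+$ embeds isometrically in $W_D$, with its intersection with $E$ going to $V_{DE}$. Use these embeddings to attach $C^+$ along the sets $C^+\cap D$.

Let $\widehat A$ be the component containing $C^+$, with its path metric. It maps to $M'$. Since $H_1$ normalizes $\Gamma'$, it acts on $\widehat A$, and the quotient $A$ is compact and maps to $M$. Let $dev:\widetilde A\to\mathbb H^n$ be the lift to universal covers that is the inclusion on a chosen lift of $C^+$. Call the lifts of the components of the $W_D$ *bodies*. The map $dev$ embeds each body as a convex set.

**Lemma 3.6.** *The map $dev$ is injective, satisfies $d(y,y')\le\lambda'd(dev\,y,dev\,y')+\lambda'$, and has $\mu$-quasiconvex image.*

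**Proof.** By (LG) it suffices to show that $d(y,y')\le\lambda\,d(dev\,y,dev\,y')$ whenever $d(y,y')\le R$. Injectivity then follows because $R\ge\lambda'$. Let $\alpha$ be a shortest path from $y$ to $y'$.

Suppose first that $\alpha$ meets a lift of $C^+$, which we may take to be $C^+$ itself. Consider the open $R_1$-neighborhood of $C^+$ in the set of Lemma 3.5(1). It is a union of convex sets whose nerve is a cone, so it is contractible. By (b) it maps to $\widehat A$ by a local homeomorphism. It therefore lifts to $\widetilde A$, with inverse $dev$, and the lift contains all points at distance less than $R_1$ from $C^+$. Now apply Lemma 3.5(1).

Suppose next that $\alpha$ meets no lift of $C^+$. If it lies in one body, we are done by convexity. Otherwise let $V_0,\dots,V_s$ be the lifts of pieces $V_D$ through which it passes in turn. Let $D_i$ be their labels and $W_i\supset V_i$ the corresponding bodies.

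By convexity, $\alpha$ never returns to a lifted piece it has left. It meets at most one lift of each $\Sigma_D$. Hence $D_0,\dots,D_s$ is a path without backtracking, and $\alpha$ meets exactly one boundary hyperplane $\Pi_i$ of $W_i$. By (a), the faces through which $\alpha$ enters and leaves $V_i$ are a definite distance apart. So $s$ is bounded in terms of $R$, and we may assume $s\le R_2$.

By (a) again, suitable normal vectors of the $\Pi_i$ have the same Gram matrix as the $v_{D_i}$. Their span is non-degenerate, by anisotropy. So Witt's theorem gives an isometry of $\mathbb H^n$ carrying each $\Pi_i$ to $\partial D_i$.

In the ball of radius $(\lambda+1)R$ about $dev\,y$, the body $W_i$ coincides with a half-space bounded by $\Pi_i$. The piece shared by $W_i$ and $W_{i+1}$ coincides there with the intersection of the two half-spaces. The piece $V_{i+1}$ lies between $\Pi_i$ and $\Pi_{i+2}$, while $W_i$ and $W_{i+2}$ lie on the far sides of these hyperplanes. This determines all the sides, except in the cases listed in Lemma 3.5(3).

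So the union of these half-spaces is congruent to a set in Lemma 3.5(2) or (3). The path provided by that Lemma stays in the ball, and hence lifts to $\bigcup W_i$. This proves the Lemma.

Thus $H=\pi_1A$ is a convex cocompact subgroup of $\Gamma$ containing $H_1$. Apply Lemma 3.1 to $dev\,\widetilde A$, obtaining a convex set $\widetilde C$, and put $C=\widetilde C/H$.

We transplant $g_x$ to $\widetilde C$. Use the metric of Lemma 3.4 within distance $r'+1$ of $C^+$, its translates near the $H$-translates of $C^+$, and $g^0$ elsewhere. By Lemma 3.6 and the choice of $R_1$, these neighborhoods are disjoint. For the same reason, a point of $\widetilde C$ at distance between $r'$ and $r'+1$ from $C^+$ is within $r+1$ of some $D\in\mathcal D_1$, and there $g_x=g^0$.

So we obtain hyperbolic metrics $g_x=g^0+O(\theta)$ on $C$, equal to $g^0$ on all the bodies. Let $\rho_x$ be the holonomy of $g_x$.

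Let $\Gamma_D\subset\Gamma$ be the holonomy group of the component of $W_D$ containing $o_D$, based at that point. It does not depend on the system, and $\Gamma_{hD}=h\Gamma_Dh^{-1}$ for $h\in H_0$. For $D\in\mathcal D_1$ it lies in $H$.

**Lemma 3.7.**

1. *The conjugacy class of the inclusion is open and closed in $Hom(\Gamma_D,Isom\,\mathbb H^n)$. On this class the conjugating isometry is unique and varies continuously.*
2. *If $D$ and $E$ cross, the limit set of $\Gamma_D\cap\Gamma_E$ spans $\mathbb R^{n,1}$, so this group has trivial centralizer.*
3. *For $D\in\mathcal D_1$, the restriction of $\rho_x$ to $\Gamma_D$ is conjugation by the isometry $p$ that Lemma 3.4(2) assigns to the corresponding component of $\widetilde L_1$.*

**Proof.** The group $\Gamma_D\cap\Gamma_E$ contains a group acting cocompactly on a lifted component of $V_{DE}$. That component has a face in $\partial D$ and a face in $\partial E$. Each of these faces is bounded by complete subspaces of codimension two, and by at least two of them, since its stabilizer is discrete and cocompact. So the limit set spans both hyperplanes. This gives 2.

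In particular $\Gamma_D$ fixes no ideal point, so the conjugation map is injective and proper. Together with (KS) this gives 1.

Finally, the component of $\widetilde L_1$, its normal rays and its bodies lie in one connected region where $g_x=g^0$. This gives 3.

### V. The metrics on $N$.

By Lemma 3.2 the metrics $g_x$ extend from $C$ to $\mathbb H^n/H$. Let $\psi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. With $t$ the distance to $C$, put
$$\sigma(x)=(1-\psi(t/T))\,g_x+\psi(t/T)\,g^0.$$

For $T\le t\le2T$ this metric has the form $dt^2+e^{2t}h(t)$. Here $h(t)$ stays in a compact family of metrics on $\partial C$, and its first two $t$-derivatives tend to zero uniformly as $T\to\infty$. Near a point at height $t_0$, dilate the coordinates of $\partial C$ by $e^{t_0}$. The metric is then $C^2$-close to the hyperbolic metric $dt^2+e^{2(t-t_0)}\cdot(\text{flat})$. Hence for large $T$ all the $\sigma(x)$, $x\in Sol$, are $\epsilon$-pinched.

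By (BHW), the compact set $\{t\le2T+1\}$ embeds in a finite cover $N$ of $M$ with $H\subset\pi_1N$. Extend $\sigma(x)$ to $N$ by $g^0$. This proves item 1 of Theorem 3. Since $\sigma(x)=g^0+O(\theta)$, it also proves the final assertion.

### VI. Reading off the angles.

**Admissible representations.** Consider a variable which occupies the slot $e$ and occurs in $d\le3$ equations. After conjugation by an element of $H_0$, we may suppose that it occurs in the block $K$. Then $U=F_e\cap H_1$ is the kernel of the map $F_e\to\mathbb Z/d$ sending every generator to $1$.

Let $J$ be generated by $U$ and the $\Gamma_D$, for $D$ along the two connected graphs $F_eL_e^\pm$. This group is finitely generated, since there are finitely many such $D$ modulo $U$.

Suppose $\rho:J\to Isom\,\mathbb H^n$ restricts on each of these $\Gamma_D$ to conjugation by some $p_D$. By Lemma 3.7(2), $p_D$ has a constant value $p^\pm$ along each of the two graphs. For $a\in U$ we have $\Gamma_{aD}=a\Gamma_Da^{-1}$, and so $\rho(a)=p^\pm a(p^\pm)^{-1}$ for both signs.

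Thus $(p^-)^{-1}p^+$ centralizes $U$. It fixes the endpoints of the geodesics of the slot $e$, and hence fixes $S_e$ pointwise. Call $\rho$ *admissible* if this isometry is a rotation $R_e(x)$, and call $x$ the *angle* of $\rho$. The angle is continuous and invariant under conjugation of $\rho$. The group $J$ and the angle are unchanged if we use another block $fK$, $f\in F_e$, because $F_e$ normalizes $J$ and commutes with $R_e$.

For an equation with word $(e_1,\dots,e_m)$, let $G$ be generated by the groups $J_1,\dots,J_m$ of its variables and by the $\Gamma_D$ along its $m$ arcs. Call a representation of $G$ admissible if it is admissible on each $J_i$ and is a conjugation on each of these $\Gamma_D$. The arcs give $p^+_{e_i}=p^-_{e_{i+1}}$. Therefore *the angles of an admissible representation of $G$ satisfy* (3.1).

For both $J$ and $G$, the admissible representations form an open and closed set, by Lemma 3.7(1). This set is compact modulo conjugation, since the angles determine the representation once one $p_D$ is fixed. By Lemmas 3.4(2) and 3.7(3), $\rho_x$ is admissible and its angles are the values of the variables.

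Fix finite generating sets for the finitely many groups $J$ and $G$ just described. For each equation and each variable of the system, use one conjugate of these data lying in $H$. Up to conjugacy, only finitely many configurations $(G;J_1,\dots,J_m)$ with generating sets then occur, *over all systems*.

**Profiles.** Let $B$ be one of these groups, acting on a Hadamard manifold. A *center* is a minimum $c$ of the convex function $\sum d(c,\gamma c)^2$, the sum being over the generators. The associated *profile* is the point $(d(c,\gamma c))_{\gamma\in B}$ of the metrizable space $\mathbb R^B$.

Let $g$ be a negatively curved metric on $N$, scaled so that its maximal curvature is $-1$. Two generators of $B$ have different axes in $\widetilde N$, so the function above is proper. It is not constant on any segment, since such a segment would lie on the axis of every non-trivial generator. Hence the center is unique and depends continuously on $g$. A diffeomorphism homotopic to the identity has a lift commuting with $\pi_1N$. So the profile is a continuous function on $\mathcal T^\infty(N)$.

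Let $\mathcal P(B)$ be the set of profiles of admissible representations. It is compact. Let $\mathcal P'(B)$ be the set of profiles of those other representations in $Isom\,\mathbb H^n$ that have a center. It is closed, because the non-admissible representations form a closed set and a bound on the profile at the generators gives compactness.

A profile determines the orbit of the center up to isometry. The orbits of an admissible representation span $\mathbb R^{n,1}$, so its profile determines it up to conjugacy among all representations. This has two consequences.

First, $\mathcal P(G)$ and $\mathcal P'(G)$ are disjoint. Choose a closed neighborhood $\mathcal N(G)$ of $\mathcal P(G)$ which misses $\mathcal P'(G)$ and on which the coordinates of the generators are bounded.

Second, $e^{i\cdot\text{angle}}$ is a continuous function on $\mathcal P(J)$. Extend it to a continuous function $\zeta:\mathbb R^J\to\mathbb C$.

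**Lemma 3.8.** *There is a $\delta>0$, independent of the system and of $N$, such that the following holds. Suppose $g\in\mathcal{MET}^\delta(N)$ has its $G$-profile in $\mathcal N(G)$. Then this profile lies in the interior of $\mathcal N(G)$. Moreover, the values of $\zeta$ on the profiles of $J_1,\dots,J_m$ are non-zero, and their arguments are within $\eta/7$ of a solution of (3.1).*

**Proof.** Otherwise there are counterexamples $(N_j,g_j)$ with pinching tending to zero. We may assume that they have the same configuration $(G;J_1,\dots,J_m)$.

Identify $\widetilde N_j$ with $\mathbb H^n$ by exponential maps at the center of $G$ and at a fixed point $o$. By the Rauch comparison theorem, on each fixed ball the bi-Lipschitz constants of these identifications tend to $1$. The generators have bounded displacement at the centers. So a subsequence of the actions converges to a representation $\rho:G\to Isom\,\mathbb H^n$ with center $o$.

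The profile of $\rho$ lies in the closed set $\mathcal N(G)$, so $\rho$ is admissible. Hence the $G$-profiles converge to a point of $\mathcal P(G)$, and eventually lie in the interior of $\mathcal N(G)$.

The group $\rho(J_i)$ fixes no ideal point, so the function defining its centers is proper. By convexity, the centers of $J_i$ in $\widetilde N_j$ stay at bounded distance from $o$, and a subsequence converges to a center of $\rho|J_i$. Thus the arguments of the values of $\zeta$ converge to the angles of $\rho$. These satisfy (3.1), which is a contradiction. This proves the Lemma.

Let $O\subset\mathcal T^\delta(N)$ be the set of classes whose $G$-profile lies in $\mathcal N(G)$ for every equation of the system. It is closed, and by Lemma 3.8 it is open. For $[g]\in O$ let $u[g]$ assign to each unprimed variable the argument of $\zeta$ on the profile of its group $J$. The map $u$ is continuous. By Lemma 3.8 and the end of part II it takes values in $App$.

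It remains to evaluate $u$ on $\sigma(x)$. In $(\widetilde N,\sigma(x))$ the set $\widetilde C$ is convex and $H$-invariant. It is isometric to a convex subset of $\mathbb H^n$ on which $H$ acts by $\rho_x$. Nearest point projection to a convex set does not increase displacements, so the centers lie in $\widetilde C$ and are centers of $\rho_x$.

Hence the profiles of $\sigma(x)$ are those of $\rho_x$, multiplied by the factor coming from the normalization of curvature. That factor lies between $(1+\delta)^{-1/2}$ and $1$. There are finitely many sets $\mathcal P(G)$ and $\mathcal P(J)$, and they are compact. So, after decreasing $\delta$ independently of the system, $[\sigma(x)]$ lies in $O$ and $u[\sigma(x)]$ is within $\eta$ of $x$. This completes the proof of Theorem 3.
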